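\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Approximation Schemes for TSP with Neighborhoods in the Plane,\\ Without Fatness or Without Disjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the TSP with neighborhoods (TSPN), one must find a shortest closed curve meeting each of $n$ regions. We give the first approximation scheme for arbitrary pairwise disjoint connected polygonal regions in the plane. For fixed $\eps$ it finds a $(1+\eps)$-approximate tour in time $N^{O(1)}n^{O((\log\log n)^2)}$, where $N$ is the input size. Previously only a constant factor was known, and it was open whether the problem is APX-hard. We also give the first polynomial-time approximation scheme for disks of arbitrary radii that may overlap arbitrarily. It applies more generally to regions that are unions of disks of size comparable to their own.
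\end{abstract}

\section{Introduction}

A salesman must call on $n$ customers, and the $i$th customer will meet him anywhere in a connected region $P_i$ of the plane. Planning his shortest round trip is the \emph{TSP with neighborhoods} (TSPN) of Arkin and Hassin~\cite{AH}. It contains the Euclidean TSP, so it is NP-hard. Mitchell~\cite{M07} presented a polynomial-time approximation scheme (PTAS) under two hypotheses, that the regions are fat and that they are pairwise disjoint, and asked whether fatness is needed. The hypotheses cannot both be dropped, since the problem then becomes APX-hard~\cite{dB}.

Our main result (Theorem~\ref{thm:main}) drops fatness. For pairwise disjoint connected polygonal regions of any shapes and sizes, with total complexity $N$, and for fixed $\eps>0$, we compute a $(1+\eps)$-approximate tour in time
\[
N^{O(1)}\,n^{O((\log\log n)^2)} .
\]
Hence the problem is not APX-hard unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O((\log\log n)^2)})$. Whether it is APX-hard was listed as open in~\cite{GS}. The running time is not polynomial, so we fall short of the PTAS that Mitchell asked for, by the factor $(\log\log n)^2$ in the exponent.

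Our second result (Theorem~\ref{thm:round}) drops disjointness and is a true PTAS. It needs a stronger kind of fatness, which we call roundness. In particular, it handles any $n$ disks in time $(n/\eps)^{O(1/\eps)}$. Both algorithms are deterministic.

\paragraph{Related Work.}
The TSP on points has a PTAS, by Arora~\cite{Arora} and Mitchell~\cite{M99}. For arbitrary connected regions there is an $O(\log n)$-approximation~\cite{MM}. For disjoint connected regions the best previous ratio was the constant of Mitchell~\cite{M10}. Approximation schemes were known for disjoint unit disks~\cite{DM}, for fat weakly disjoint regions in doubling metrics (Chan and Jiang~\cite{CJ}), and for parallel segments of similar length (Ghaseminia and Salavatipour~\cite{GS}). Spirkl~\cite{Sp} found gaps in the proofs of~\cite{DM,M07} and closed some of them; we use neither proof. Bateni et al.~\cite{BDHM} gave a PTAS for group Steiner tree, and a $(2+\eps)$-approximation for tours, in planar graphs in which each group lies on a face. In their setting the solution cannot cross a region.

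For overlapping disks, Bandyapadhyay et al.~\cite{BCL} gave a PTAS when all radii are equal. For arbitrary radii the best previous ratio was the constant of Dumitrescu and T\'oth~\cite{DT}.

We borrow several ideas. Guessing cheap planar separators underlies the quasi-polynomial schemes of~\cite{AHW,MRR}. Taking the separators in a Voronoi diagram of the unknown solution, whose vertices are determined by a few sites each, is due to Marx and Pilipczuk~\cite{MP}; see also~\cite{PLW}. We split pieces as in Frederickson's $r$-divisions~\cite{Fr}. Chuzhoy and Ene~\cite{CE} earlier brought a separator-based scheme, for independent sets of rectangles, down to an exponent polynomial in $\log\log n$. The scheme for disks combines Arora's portals with a variant of Dudley's approximation of convex sets~\cite{Du}.

\paragraph{Preliminaries.}
The regions $P_1,\dots,P_n$ are compact and connected. A region is \emph{polygonal} if it is a finite union of points, segments and triangles. It is \emph{$\alpha$-round} if it is a finite union of disks, each of radius at least $\alpha$ times the diameter of the region. Here $\alpha\le 1/2$ is a positive constant; a disk is $\frac12$-round. We write $N$ for the total number of these primitives. We compute with real numbers. For rational input polynomially many bits suffice, with square roots approximated.

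Let $T^*$ be an optimal tour and $L^*$ its length. We fix points $p_i\in P_i\cap T^*$ and may assume that $T^*$ is a polygon with vertices among them. We take $1/\eps$ to be a large integer and prove the ratio $1+O(\eps)$. To \emph{guess} an object is to try all its possibilities and keep the shortest valid tour found. Logarithms are to base 2.

\section{Structural Results}

We first locate the tour. Related arguments appear in~\cite{Sp}, and enumerating convex grid polygons up to a transformation is as in~\cite{KNO}.

\begin{lemma}\label{lem:loc}
For polygonal or round regions, we can compute in time $2^{O(1/\eps)}N^{O(1)}$ a list of tours and a list of squares such that either some listed tour has length $(1+O(\eps))L^*$, or some listed square $U$ contains $T^*$ and has side at most $16\diam(T^*)$.
\end{lemma}

\begin{proof}
Let $D=\min_x\max_i\dist(x,P_i)$. Then $D\le\diam(T^*)\le L^*/2\le nD$. If $D=0$, a single point is a tour. Otherwise guess $\Delta=2^jD$ with $\diam(T^*)\le\Delta<2\diam(T^*)$. List the squares of side $8\Delta$ centered at one point of each region. If some region has diameter at most $2\Delta$, its square contains $T^*$.

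If not, take a grid of spacing $\eps\Delta$ and let $K$ be the convex hull of the cells that meet $T^*$. It has diameter at most $2\Delta$ and perimeter at most $L^*+O(\eps\Delta)$. Every region meets $K$ and none fits inside, so $\partial K$ is a tour. Up to translation there are $2^{O(1/\eps)}$ candidates for $K$, since $K$ is determined by four monotone staircases. For each candidate we look for a translate whose boundary meets all regions. This search and the computation of $D$ are semialgebraic problems of constant degree in a constant number of variables, so they take polynomial time~\cite{BPR}.
\end{proof}

From now on we assume the second outcome, guess $U$, and scale it to have side 8. Thus $\diam(T^*)\ge 1/2$ and $L^*\ge1$. Until Section~\ref{sec:round}, the regions are polygonal and pairwise disjoint.

Let $H$ be the least power of two with $2^H\ge(n/\eps)^4$. A \emph{square of level $t$}, for $0\le t\le H$, is a half-open cell of side $s_t=\eps2^{-t}$ in a nested family of grids. We use only the level-0 squares meeting $U$ and their subsquares. Squares of level $H$ are \emph{pixels}. We guess the offset of the grids among the multiples of $s_H$.

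\begin{lemma}[Arora's Structure Theorem~\cite{Arora}]\label{lem:arora}
For some offset there is a closed polygonal curve $S\subset U$ of length $L\le(1+O(\eps))L^*$ that meets the pixel of every $p_i$, crosses grid lines transversally and away from grid points, and crosses the boundary of every square at most $r=\Theta(1/\eps)$ times.
\end{lemma}

This is Arora's theorem for the centers of the pixels containing the $p_i$, without the step that moves crossings to portals. (His normalization of the distances between points serves only to make an edge cross grid lines $O(\text{length}/s_H)$ times, which holds for pixel centers.) Note that $\diam(S)\ge1/3$ and that $S$ meets $O(L/s_t)$ squares of level $t$.

\paragraph{Voronoi forests.}
Triangulate a large triangle so that every region and every closed pixel is a subcomplex, and regard the result, with its outer face, as a triangulated sphere. Let $\Gamma$ be the graph of its barycentric subdivision. It has a \emph{node} for each open cell and an edge for each incidence between cells, and it is a plane triangulation of polynomial size.

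A \emph{site} is a square or the complement of a square. Sites and regions are connected unions of cells, and we identify them with their node sets, which are connected in $\Gamma$. If $S$ passes directly from one site into another, some edge joins the two.

Number the edges of $\Gamma$, starting with those that have both ends in the same region, and give the $j$th edge length $2^j$. Different paths then have different lengths. Fix once and for all a rooted spanning tree of each site.

A \emph{system} $V$ is a set of pairwise disjoint sites. Every node has a unique shortest path to $\bigcup V$, and the site where that path ends \emph{owns} the node. These paths and the spanning trees of the sites form a spanning forest $F_V$ with one tree per site. It has three basic properties.

\begin{description}
\item[(F1)] If $a$ owns $x$, the path in $F_V$ from $x$ to the root of $a$ depends only on $x$ and $a$.
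\item[(F2)] Delete some sites of $V$, or replace them by subsites. A node owned by a retained site keeps its owner, and an edge between two such nodes is in the new forest if and only if it was in the old one.
\item[(F3)] If a region meets $\bigcup V$, then each of its nodes is owned by a site that meets the region.
\end{description}

The first two follow from the uniqueness of shortest paths. For (F3), a path inside the region is shorter than any edge not inside a region. So the shortest path uses only edges inside regions, and by disjointness it stays in the region where it starts.

Let $\Gamma_V^*$ be the dual graph of $\Gamma$ with the duals of the edges of $F_V$ removed. It is connected, its degrees are at most 3, and by Euler's formula its cycle rank is $|V|-1$. Its \emph{core} is what remains after repeatedly deleting leaves. A \emph{junction} of $V$ is a face of $\Gamma$ that has degree 3 in the core. If $|V|\ge3$, the core is a subdivision of a cubic plane multigraph on $2|V|-4$ junctions.

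\begin{lemma}\label{lem:junction}
An edge $e\notin F_V$ is dual to a core edge if and only if its ends have different owners, or they have the same owner and each side of the cycle that $e$ closes in $F_V$ contains another site. Every junction of $V$ is a junction of a subsystem of three or four sites.
\end{lemma}

\begin{proof}
If the owners differ, $e$ belongs to the cut around a tree of $F_V$, so its dual lies on a cycle of $\Gamma^*_V$. If they agree, its dual is a bridge, which survives exactly when there is a cycle on each side of it. By duality, a side has a cycle exactly when it contains another tree of $F_V$.

Given a junction $f$, take the owners of its three nodes. For each edge of $f$ whose ends have the same owner, take also one site on the side of its cycle away from $f$. If $f$ has three or two owners, we have taken three sites. If it has one, we have taken four, since the three far sides are disjoint. By (F1) and (F2), the owners and cycles are the same in this subsystem. The side of each cycle that contains $f$ also contains a chosen site, namely the second owner or the site chosen for another edge. So all three edges of $f$ still satisfy the criterion.
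\end{proof}

\paragraph{Pieces.}
For a set $\Phi$ of faces, let $\partial\Phi$ be the set of edges with exactly one incident face in $\Phi$. Consider a triple $\Pi=(Z,I,\Phi)$, where $V=Z\cup I$ is a system, $Z\cap I=\emptyset$, and $I$ consists of squares of one level that meet $S$. The sites of $Z$ are \emph{bought}: their boundaries will be part of our tour. Let $X(\Pi)$ be the set of regions that miss all sites of $Z$ and have all their incident faces in $\Phi$. We call $\Pi$ a \emph{piece} if the following hold.

\begin{description}
\item[(P1)] All faces incident to a site of $I$ are in $\Phi$. Both ends of every edge of $\partial\Phi$ are owned by sites of $Z$.
\item[(P2)] $S$ is not contained in $\bigcup I$, and it leaves $\bigcup I$ only into sites of $Z$.
\item[(P3)] Every region of $X(\Pi)$ meets a pixel that lies in $\bigcup I$ and meets $S$.
\end{description}

The \emph{links} of $\Pi$ are the edges of $\partial\Phi$ that are not in $F_V$. Put $m(\Pi)=|V|$, and let $\beta(\Pi)$ be $|Z|$ plus the number of links. The \emph{arcs} of $\Pi$ are the maximal subpaths of $S$ in $\bigcup I$. They end on boundaries of sites of $Z$, so there are at most $r|Z|$ of them.

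\begin{lemma}\label{lem:describe}
$X(\Pi)$ can be computed in polynomial time from $Z$, the links, the owners of their ends, and one more bit.
\end{lemma}

\begin{proof}
Add, modulo 2, the links and the paths in $F_V$ from their ends to the roots. These paths are known by (F1). The sum differs from $\partial\Phi$ by a subforest of $F_V$ in which only roots can have odd degree. Each tree has a single root, so this subforest is empty. Finally, $\partial\Phi$ determines $\Phi$ up to complement.
\end{proof}

To \emph{refine} a piece is to replace each square of $I$ by those of its four children that meet $S$. By (F2), the result is a piece with the same $Z$, $\Phi$, links and regions.

The other operation is to \emph{split} a piece. For parameters $b\ge C\ge1$, define its \emph{weight} as
\[
\mu(\Pi)=\frac{m(\Pi)}{b^2}+\frac{\beta(\Pi)}{Cb}.
\]

\begin{lemma}\label{lem:split}
There is an absolute constant $c_0$ with the following property. For a piece $\Pi=(Z,I,\Phi)$, let $\sigma=c_0\sqrt{m(\Pi)}$. There are a set $Y\subseteq I$ with $|Y|\le\sigma$ and two possibly empty pieces $\Pi_i=(Z_i,I_i,\Phi_i)$ such that:
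\begin{description}
\item[(a)] $I_1,I_2,Y$ partition $I$, and $Z_i\subseteq Z\cup Y$. The sets $X(\Pi_1),X(\Pi_2)$ partition the regions of $X(\Pi)$ that miss $\bigcup Y$.
\item[(b)] Every link of $\Pi_i$ is a link of $\Pi$ or an edge of a junction of $V=Z\cup I$.
\item[(c)] $\beta(\Pi_1)+\beta(\Pi_2)\le\beta(\Pi)+\sigma$. Moreover,
\[
\mu(\Pi_1)+\mu(\Pi_2)\le\mu(\Pi)+\frac{2\sigma}{Cb},\qquad \mu(\Pi_i)\le\frac23\mu(\Pi)+\frac{2\sigma}{Cb}.
\]
\end{description}
\end{lemma}

\begin{proof}
If $|V|\le2$, take $Y=I$. Otherwise partition the faces into \emph{atoms}. Each junction is an atom. For each edge of the cubic multigraph, the inner vertices of the corresponding core path, with the deleted trees hanging from them, form a possibly empty \emph{path atom}. The atoms are the vertices of a planar graph of size $O(|V|)$, namely the cubic multigraph with each edge subdivided once.

Say that a site \emph{touches} a face if it owns one of its nodes. By Lemma~\ref{lem:junction}, an edge not dual to a core edge has a single owner. So an inner face of a core path has the same owners as each of its two core edges, and a hanging tree brings in no new owner. Hence at most three sites touch any atom.

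Distribute $\mu(\Pi)$ over the atoms. The contribution of a site goes to one atom that it touches, and that of a link goes to the atom containing its incident face in $\Phi$. The planar separator theorem~\cite{LT} gives a set $\Sigma$ of $O(\sqrt{|V|})$ atoms that divides the others into two nonadjacent \emph{sides}, each of weight at most $\frac23\mu(\Pi)$. Move into $\Sigma$ the junctions at the ends of its path atoms. Now no edge of $\Gamma_V^*$ joins faces on different sides. The faces touched by one site are connected in $\Gamma_V^*$, as one sees by walking around its tree. Therefore:
\begin{quote}
$(*)$ A site that does not touch $\Sigma$ touches only one side.
\end{quote}
Let $Y$ consist of the sites of $I$ that touch $\Sigma$. Among the sites that touch side $i$, let $Z_i$ be those in $Z\cup Y$ and $I_i$ the others. Let $\Phi_i$ consist of the faces of $\Phi$ on side $i$. By $(*)$, the sets $I_1,I_2,Y$ partition $I$.

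\emph{(P1) and (b).} The first half of (P1) follows from $(*)$. Let $e\in\partial\Phi_i$. The owners of its ends touch side $i$. If $e\in\partial\Phi$, they are in $Z$. Otherwise they also touch a face not on side $i$, so by $(*)$ they are in $Z\cup Y$. Thus they are in $Z_i$. By (F2), dropping the sites outside $Z_i\cup I_i$ changes neither these owners nor whether $e$ is a forest edge. A new link is therefore dual to an edge of $\Gamma_V^*$ from side $i$ to $\Sigma$. It joins different atoms, so it is an edge of a junction. There are at most $3|\Sigma|$ new links.

\emph{(P2).} Suppose that $S$ passes from $a\in I_i$ into a site $a'\in V$. The two touch a common face, which by $(*)$ is on side $i$. So $a'\in Z_i\cup I_i$.

\emph{(P3) and (a).} Let $R\in X(\Pi)$ miss $\bigcup Y$. By (P3) and (F3), all its nodes are owned by sites of $I\setminus Y$. Since $R$ is connected, $(*)$ puts all its incident faces on one side $i$. Hence $R\in X(\Pi_i)$, and the square of $I$ containing the pixel given by (P3) is in $I_i$. Conversely, let $R\in X(\Pi_i)$. A site of $Z\cup Y$ meeting $R$ would touch side $i$ and so belong to $Z_i$. Thus $R$ misses $Z\cup Y$ and is in $X(\Pi)$.

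\emph{(c).} Apart from the new links and the at most $3|\Sigma|$ sites touching $\Sigma$, every site or link of $\Pi_i$ had its contribution placed on side $i$, and it has the same contribution in $\Pi_i$. The bounds follow for large $c_0$, since $1/b^2\le1/(Cb)$.
\end{proof}

\section{Approximation Scheme}

We refine and split $S$ level by level, buying the squares of each $Y$. Keeping $\beta=O(b)$ at one level will cost $O(L/b)$. There are $H$ levels, so $b$ must typically be at least $H/\eps$. Naming that many sites takes about $H^2/\eps$ bits, which gives only a quasi-polynomial number of subproblems.

To do better, we vary $b$ from level to level. At a few levels we pay more and make the boundaries very small, so that they are cheap to name from scratch. At the other levels we name the boundaries relative to those at an earlier level.

Let $C=128c_0$, with $c_0$ a positive integer, and let $k=C\eps^{-1}H\log H$. For $1\le t\le H$, let $g_t$ be the largest power of two dividing $t$, and put
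\[
b_t=k/g_t .
\]
Then $b_t\ge C$. Since $\sum_t g_t\le H\log H$, we have $\sum_t1/b_t\le\eps$.

For a square $Q$ met by $S$, let $\Pi_Q$ be the piece with $Z=\{Q^c\}$, $I=\{Q\}$ and all faces, where $Q^c$ is the complement of $Q$. Its regions are those contained in $Q$. The \emph{decomposition} is built as follows. Pieces with $I=\emptyset$ have no regions and are discarded.

\begin{description}
\item[Level 0.] Buy one level-0 square $Q_0$ that meets $S$. Start with $\Pi_{Q_0}$ and with the piece that has $Z=\{Q_0\}$, all other level-0 squares meeting $S$ as $I$, and all faces.
\item[Level $t=1,\dots,H$.] Refine every piece. Using weights with $b=b_t$, split pieces as long as any has $\mu>1$, and buy the squares of each $Y$. If $t<H$, add $\Pi_Q$ for each square $Q$ bought at this level. It counts as a child of the piece whose split bought $Q$.
\item[Last step.] In each piece with $X(\Pi)\ne\emptyset$, buy all the pixels of $I$. We regard this as a split with $Y=I$.
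\end{description}

At the end of level $t\ge1$, every piece has $m\le b_t^2$ and $\beta\le Cb_t$. At all times, different pieces have disjoint sets $\bigcup I$ and, by Lemma~\ref{lem:split}(a), disjoint sets of regions.

\begin{lemma}\label{lem:cost}
The sides of the bought squares sum to $O(\eps L)$. Every piece has $\beta=O(k)$, every split buys $O(rk)$ squares, and the decomposition has depth $O(H\log k)$.
\end{lemma}

\begin{proof}
Fix a level $t\ge1$. A split has $\sigma\le c_0b_t\sqrt\mu$, so the error term in Lemma~\ref{lem:split}(c) is at most $\sqrt\mu/64$. As $\mu>1$, each of the two new pieces has weight at most $\frac34\mu$.

A piece starts the level with $m=O(k^2)$ and $\beta\le Ck$, so its weight is $O(k^2/b_t^2)$. A chain of splits thus has length $O(\log k)$, and along it the bound on $\sigma$ decreases geometrically from $O(k)$. The last step buys at most $b_H^2=O(rk)$ pixels per piece. This proves the second sentence.

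Let $M$ be the total weight just after refining, and let $A$ be the sum of $\sqrt\mu$ over all pieces split at this level. Among the pieces with $(4/3)^j<\mu\le(4/3)^{j+1}$, none descends from another, so their weights sum to at most $M+A/64$. Hence
\[
A\le(M+A/64)\sum_{j\ge0}(3/4)^{j/2}\le8M+A/8,
\]
and $A\le16M$.

Let $B_t$ be the sum of $\beta$ at the end of level $t$, and let $\sigma_t$ be the sum of $\sigma$ over its splits. Let $n_t=O(L/s_t)$ be the number of level-$t$ squares meeting $S$. The sum of $m$ after refining is at most $n_t+B_{t-1}$, so
\[
\sigma_t\le16c_0b_tM\le16c_0\Bigl(\frac{n_t}{b_t}+\frac{2B_{t-1}}C\Bigr)=O\Bigl(\frac{n_t}{b_t}\Bigr)+\frac{B_{t-1}}4 .
\]
Each new piece $\Pi_Q$ has $\beta=1$, so $B_t\le B_{t-1}+2\sigma_t$. Therefore
\[
s_tB_t\le\tfrac34s_{t-1}B_{t-1}+O(L/b_t).
\]
With $B_0=2$ this gives $\sum_ts_tB_t=O(\eps L)$, and then $\sum_ts_t\sigma_t=O(\eps L)$. Finally, $Q_0$ has side $\eps$, and the last step involves at most $n$ pieces and adds at most $nb_H^2s_H=O(\eps)$.
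\end{proof}

The \emph{frame} of a piece is the pair $(Z,X(\Pi))$.

\begin{lemma}\label{lem:count}
Without knowing $S$, we can list in time $2^{O(rk\log k)}N^{O(1)}$ a family of frames and a family of sets of squares that include the frames of all pieces of the decomposition and all the sets $Y$.
\end{lemma}

\begin{proof}
The \emph{record} of a piece consists of the data in Lemma~\ref{lem:describe}, together with one square of $I$ on each arc, called an \emph{anchor}. It has $O(r\beta)$ items.

Suppose that we know the record of a piece $\Pi'=(Z',I',\Phi')$ at the end of level $t'\ge1$, and let $t>t'$. Every square of $I'$ lies on an arc and $|I'|\le k^2$, so every such square is within $k^2$ grid steps of an anchor. Let $\mathcal U$ consist of $Z'$, the level-$t'$ squares within $k^2$ steps of an anchor, their subsquares down to level $t$, and the complements of these squares. For $t'=0$ no record is needed: there are no links, and we take all sites down to level $t$. In both cases $|\mathcal U|\le k^{O(1)}4^{t-t'}$, and $\mathcal U$ contains every site of every descendant of $\Pi'$ down to level $t$.

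By Lemmas~\ref{lem:split}(b) and~\ref{lem:junction}, a link of such a descendant is a link of $\Pi'$ or an edge of a junction of at most four sites of $\mathcal U$. Four sites have at most four junctions, which we can compute. So each item of the descendant's record is chosen from a known list of size $2^{O(t-t'+\log k)}$.

Apply this with $t'=t-g_t$. Given the record of its ancestor at the end of level $t'$, the record of a piece at the end of level $t$ is specified by
\[
O\bigl(rb_t(g_t+\log k)\bigr)=O\bigl(rk\,(1+g_t^{-1}\log k)\bigr)
\]
bits. Iterating $t\mapsto t-g_t$ reaches 0 and uses each power of two at most once as $g_t$. The total is $O(rk(\log H+\log k))=O(rk\log k)$ bits.

Any other piece at level $t$, and any set $Y$ bought there, is specified by $O(rk)$ further items relative to a record at the end of level $t-1$. This takes another $O(rk\log k)$ bits. We decode all bit strings of this length, discard the malformed ones, and apply Lemma~\ref{lem:describe}.
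\end{proof}

\begin{theorem}\label{thm:main}
For $n$ pairwise disjoint connected polygonal regions of total complexity $N$, a $(1+\eps)$-approximate TSPN tour can be computed in time
\[
N^{O(1)}\,2^{O(\eps^{-2}H\log H\,\log(H/\eps))},\qquad H=O(\log(n/\eps)).
\]
For fixed $\eps$ this is $N^{O(1)}n^{O((\log\log n)^2)}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:loc}, and guess the offset and $Q_0$. The dynamic program of the next section runs on the families of Lemma~\ref{lem:count} in time $2^{O(rk\log k)}N^{O(1)}$, which is the stated bound. By Lemmas~\ref{lem:dp}, \ref{lem:cost} and~\ref{lem:arora}, its tour has length $(1+O(\eps))L^*$. Now rescale $\eps$.
\end{proof}

\section{The Algorithm}\label{sec:alg}

A \emph{network} over a set $Z$ of sites is a multigraph whose vertices are the members of $Z$ and some \emph{new} vertices. Each new vertex is labeled by a square, has even degree, and is connected to a member of $Z$. An edge costs the distance between the boundaries of its two sites, and a new vertex costs twice the perimeter of its square. A square \emph{serves} a region if the region meets its boundary, or if the square is a pixel that meets the region.

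A subproblem $(Z,X,\pi,p)$ consists of a listed frame $(Z,X)$, a partition $\pi$ of $Z$, and a parity vector $p\in\{0,1\}^Z$. It asks for a network over $Z$ in which the new vertices serve all of $X$, each block of $\pi$ lies in one component, and the degrees on $Z$ have parities $p$. For a square $Q$, the \emph{inner subproblem} has $Z=\{Q^c\}$, even parity, and the regions contained in $Q$.

The table keeps the cheapest network found so far for each subproblem. It is updated in $O(H\log k)$ rounds. To update an entry, we try all choices of the following:
\begin{description}
\item[(a)] a listed set $Y$ of $O(rk)$ squares, possibly empty, disjoint from $Z$;
\item[(b)] at most two subproblems $(Z_i,X_i,\pi_i,p_i)$ with $Z_i\subseteq Z\cup Y$;
\item[(c)] a multigraph $G_0$ on $Z\cup Y$ with at most $2|Z\cup Y|$ edges.
\end{description}
A choice is accepted if it meets three conditions.
\begin{description}
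\item[Coverage.] Every region of $X$ is in some $X_i$ or meets a square of $Y$.
\item[Parity.] The degrees in $G_0$ and the vectors $p_i$ sum, modulo 2, to $p$ on $Z$ and to 0 on $Y$.
\item[Connectivity.] The edges of $G_0$ and the blocks of the $\pi_i$ together connect each block of $\pi$, and they connect each square of $Y$ to $Z$.
\end{description}
We then unite $G_0$, the networks stored for (b), and the networks stored for the inner subproblems of the squares $Q\in Y$ that are not pixels, identifying $Q^c$ with $Q$. A connected region that meets $Q$ either meets its boundary or is contained in it. So the union is a valid network for $(Z,X,\pi,p)$.

Any multigraph can be thinned to at most twice as many edges as vertices without changing its components or degree parities: keep a spanning forest and delete cycles among the other edges. We store networks thinned, and we discard those costing more than a large constant times $n$. The stored networks thus have polynomial size. There are $2^{O(rk\log k)}$ subproblems and as many choices for each.

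\begin{lemma}\label{lem:dp}
For the correct guesses, the table yields a tour of length at most $L+O(\eps)$ plus eight times the sum of the sides of the bought squares.
\end{lemma}

\begin{proof}
The arcs of a piece $\Pi$ form a multigraph on $Z$. Its components and degree parities, with the frame of $\Pi$, define a subproblem. We claim that the entry for this subproblem eventually costs at most the length of $S\cap\bigcup I$ plus eight times the sides of the squares bought in splitting $\Pi$ and its descendants. We induct from the bottom of the decomposition, using one round per step.

Refining does not change the subproblem. For a final piece without regions, take $Y=\emptyset$ and let $G_0$ be the thinned multigraph of arcs. Each edge costs at most the length of its arc.

For a split, cut the arcs of $\Pi$ wherever they enter or leave a square of $Y$. By (P2), the portions outside these squares are exactly the arcs of $\Pi_1$ and $\Pi_2$. Contract each portion inside a square of $Y$ to that square. Whenever an arc passes directly between two members of $Z\cup Y$, put an edge of cost zero into $G_0$. Each arc of $\Pi$ has now become a walk with the same end sites, and every square of $Y$ lies on such a walk. This gives the parity and connectivity conditions, which survive thinning $G_0$. Coverage is Lemma~\ref{lem:split}(a), or (P3) in the last step. The portions inside a square $Q\in Y$ that is not a pixel are the arcs of $\Pi_Q$, and they pay for its inner subproblem. The claim follows.

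Unite the networks for the two pieces of level 0, and charge for $Q_0$ as for a new vertex. The result is connected, has even degrees, and serves every region. Draw each edge as a shortest segment between the two boundaries. Draw the boundary of each square once, and double alternate stretches between the segment ends on it, which are even in number. The drawing is connected and Eulerian, and its length is at most the cost of the network. Regions served by pixels need detours of total length $O(ns_H)=O(\eps)$.
\end{proof}

\section{Overlapping Round Regions}\label{sec:round}

Now the regions are $\alpha$-round and may overlap. Constants may depend on $\alpha$. We cut the plane recursively into rectangles. The regions that cross a cut may be numerous, so we replace them by a few auxiliary disks, called \emph{probes}. A tour that visits the probes nearly visits those regions, and it can be repaired cheaply.

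\begin{lemma}\label{lem:probe}
Let $\rho\ge\eta>0$ and $q=\lceil\sqrt{\rho/\eta}\,\rceil$. Let $A$ be a nonempty compact set within distance $\rho/10$ of a point $o$. There are $q$ disks of radius $\rho$, each meeting $A$, such that every disk of radius at least $4\rho$ that meets $A$ contains one of them in its $O(\eta)$-neighborhood. Given $o,\rho,\eta$, these probes are specified by $O(q)$ bits.
\end{lemma}

\begin{proof}
Let $u(\theta)$ be the unit vector in direction $\theta$. For $a\in A$, let $f_a(\theta)$ be the positive solution $t$ of $|o+tu(\theta)-a|=\rho$, and let $f=\max_af_a$. We have $0.9\rho\le f_a\le1.1\rho$ and $|f_a'|,|f_a''|=O(\rho)$. Beyond distance $0.9\rho$ from $o$, the distance to $A$ grows at rate at least $1/2$ along every ray from $o$.

Let $\theta_i=2\pi i/q$, and let $t_i$ be $f(\theta_i)$ rounded down to a multiple of $\eta$. The $i$th probe has center $o+t_iu(\theta_i)$, and it meets $A$. Since $f$ is a maximum of functions with second derivative $O(\rho)$, the cyclic second differences of the integers $t_i/\eta$ are at least $-O(1)$. They sum to zero, so they can be written down in $O(q)$ bits. Together with $t_0/\eta=O(q^2)$, they determine all the $t_i$.

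A disk $E$ of radius at least $4\rho$ that meets $A$ contains a disk of radius $2\rho$ with a point of $A$ on its boundary. Shrink this disk about its center $c$ to radius $\rho'=\dist(c,A)$, which lies in $[1.8\rho,2\rho]$. Let $a\in A$ be nearest to $c$, and let $z$ be the point of the segment $ac$ at distance $\rho$ from $a$. Then $z=o+f_a(\theta)u(\theta)$ for some $\theta$. Choose $\theta_i$ nearest to $\theta$ and put $z'=o+f_a(\theta_i)u(\theta_i)$. The point $z'$ is also at distance $\rho$ from $a$, and $|z'-z|=O(\rho/q)$. By the law of cosines,
\[
|z'-c|^2=(\rho'-\rho)^2+(\rho'/\rho)|z'-z|^2,
\]
so $|z'-c|\le\rho'-\rho+O(\eta)$. Hence the disk of radius $\rho$ about $z'$ lies in the $O(\eta)$-neighborhood of $E$. Also $\dist(z',A)\ge\rho-O(\eta)$, so $0\le f(\theta_i)-f_a(\theta_i)=O(\eta)$. The center of the $i$th probe is therefore within $O(\eta)$ of $z'$.
\end{proof}

\paragraph{Windows.}
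In this section put $\delta=\eps/n$, $H=\lceil\log(n/\eps)\rceil$ and $k=H/\eps$, and use a grid of spacing $\delta/k^2$. Enlarge the radius of every input disk by $\delta$. This preserves roundness and is undone at the end by $n$ detours of length $O(\delta)$.

We may assume $n\ge3$ by repeating a region. Perturb the $p_i$ into general position, among themselves and relative to the grid, and let $S$ be a shortest tour through them. It is a simple polygon of length $L\le(1+O(\eps))L^*$ and diameter at least $1/3$.

A \emph{window} is a closed grid rectangle of aspect ratio at most 3. For a window $W$, let $s$ be its longer side and $\ell$ the length of $S\cap W$. The root window is a smallest grid square containing $S$; the algorithm guesses it. If $W$ meets $S$ and $s>\delta$, we cut it by a grid line $\lambda$ perpendicular to its longer side and through the middle third of that side. At the root we choose the direction so that $\lambda$ crosses $S$. Then every other window that meets $S$ has its boundary crossed by $S$.

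We choose $\lambda$ so that
\begin{equation}\label{eq:good}
\text{for all }d\ge\delta/k^2,\text{ the part of $S\cap W$ within distance $d$ of $\lambda$ has length }O(d\ell/s).
\end{equation}
To see that this is possible, project the length measure of $S\cap W$ onto the longer side. By the weak Hardy--Littlewood maximal inequality, its maximal function is $O(\ell/s)$ at some point of the middle fifth. Round that point to the grid.

The recursion has depth $O(H)$. Windows whose sides $s$ lie in one dyadic range have area $\Omega(s^2)$ and bounded overlap, so $O(L/s)$ of them meet $S$. Summing over all windows that are cut,
\begin{equation}\label{eq:sum}
\sum(s+\ell)=O(HL).
\end{equation}

\paragraph{The portals and probes of a cut.}
Divide $\lambda\cap W$ into $k$ equal intervals. Those that $S$ crosses are the \emph{portals} of the cut.

Let $\eta$ be the least power of two that is at least $(s+\ell)/k^2$. It does not increase from a window to its children. Put $\rho_j=2^j\eta$ and $\kappa=12/\alpha$. In each half of $W$, \emph{zone} 0 consists of the points within $\kappa\eta$ of $\lambda$. Zone $j\ge1$ consists of the points at distance between $\kappa\rho_j/2$ and $\kappa\rho_j$. Divide zone $j$ into \emph{tiles} by a grid of spacing $\rho_j/10$. For each tile that meets $S$, apply Lemma~\ref{lem:probe} with $\rho=\rho_j$ to the part of $S$ in the tile. The resulting disks are the probes of the cut.

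\begin{lemma}\label{lem:cut}
The portals have total length $O((s+\ell)/k)$. There are $O(k)$ probes, and given $W,\lambda,\eta$ they are specified by $O(k)$ bits.
\end{lemma}

\begin{proof}
Put $D=1+\ell/s$, so that $Ds\le k^2\eta$. Zone $j$ has $M_j=O(1+s/\rho_j)$ tiles, and it is empty if $j\ge1$ and $\rho_j>s$. Let $n_j$ of its tiles meet $S$.

If $\rho_j=\Omega(s)$, then $n_j=O(1)$. Otherwise only $O(1)$ tiles of the zone are within $\rho_j/10$ of $\partial W$. For any other tile that meets $S$, the $(\rho_j/10)$-neighborhood of the tile lies in $W$ and contains length $\Omega(\rho_j)$ of $S$. These neighborhoods have bounded overlap and lie within $O(\rho_j)$ of $\lambda$, so \eqref{eq:good} gives $n_j=O(D)$. The same argument at scale $s/k$ shows that there are $O(D)$ portals, which proves the first claim.

The number of probes, and the number of bits needed to specify them once the tiles are known, is
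\[
O\Bigl(\sum_jn_j2^{j/2}\Bigr)=O\Bigl(1+\sum_j\min\Bigl\{D,\frac s{2^j\eta}\Bigr\}2^{j/2}\Bigr)=O\bigl(1+\sqrt{Ds/\eta}\bigr)=O(k),
\]
because the terms decrease geometrically on both sides of the largest. Finally, $\binom{M_j}{n_j}\le e^{2\sqrt{M_jn_j}}$ and $M_jn_j=O(k^2/2^j)$ for each nonempty zone. So another $O(k)$ bits specify the tiles.
\end{proof}

\paragraph{Demands.}
Each window has a set of \emph{demands}. Those of the root are the input regions. When $W$ is cut, we \emph{discharge} each input region among its demands that meets the line $\lambda$. We also discharge each probe among its demands whose center is within twice its radius of $\lambda$. Every other demand lies on one side of $\lambda$ and passes to the child on that side. Each new probe becomes a demand of the child containing its tile. By induction, every demand of $W$ meets $S\cap W$.

\begin{lemma}\label{lem:demand}
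There is a constant $c_1$ such that every discharged demand contains a probe of the cut in its $c_1\eta$-neighborhood, and it either meets $\lambda$ or has diameter at least $2\eta$. The demand set of each window belongs to a family of size $(n/\eps)^{O(1)}2^{O(k)}$ that can be listed without knowing $S$.
\end{lemma}

\begin{proof}
A discharged region meets $\lambda$. A discharged probe has radius at least the value of $\eta$ at an ancestor, hence at least $\eta$.

Let the demand meet $S\cap W$ at a point $a$ of zone $j$. If $j=0$, the probe of the tile of $a$ lies within $3\eta$ of $a$. If $j\ge1$, then $d=\dist(a,\lambda)\ge\kappa\rho_j/2$. A discharged region has diameter at least $d$, so $a$ lies in one of its disks of radius at least $\alpha d$. A discharged probe has radius at least $d/3$. Both radii are at least $4\rho_j$, so Lemma~\ref{lem:probe} applies.

The input regions among the demands of $W$ are those strictly on the side of $W$ of all earlier cut lines. They are determined by $W$ and the root. Now let a demand of $W$ be a probe of radius $\rho$, created at a cut $\lambda_0$ that bounds $W$ from the left, say. Let $\lambda_1,\dots,\lambda_h$ be the later cuts that bound $W$ from the left, and let $a$ be a point of the probe in $W$. Each $\lambda_i$ removes at least a third of the width of a window containing $a$, so
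\[
\dist(a,\lambda_h)\le(2/3)^h\dist(a,\lambda_0)\le(2/3)^h\cdot O(\rho).
\]
If $h\ge1$, the probe was not discharged at $\lambda_h$, so $\dist(a,\lambda_h)>\rho$. Thus $h=O(1)$.

The same holds for the other three directions, so the probes among the demands of $W$ come from $O(1)$ cuts. We specify these cuts, their probes by Lemma~\ref{lem:cut}, and one bit per probe.
\end{proof}

\begin{theorem}\label{thm:round}
For fixed $\alpha$, the TSPN on $n$ arbitrarily overlapping $\alpha$-round regions of total complexity $N$ has a PTAS with running time $N^{O(1)}(n/\eps)^{O(1/\eps)}$. In particular, this holds for arbitrary disks.
\end{theorem}

\begin{proof}
We use networks as in Section~\ref{sec:alg}, with portals in place of squares. An edge costs the distance between its portals, and a new vertex costs twice its length.

The \emph{terminals} of a window are the portals in which the arcs of $S\cap W$ end. They lie on the at most four cuts along its sides, so there are $O(k)$ of them, with $(n/\eps)^{O(1)}2^{O(k)}$ possibilities. Since $S$ is simple, the arcs form a noncrossing multigraph on the cyclically ordered terminals, and its components form a noncrossing partition. There are only $2^{O(k)}$ noncrossing partitions, and only $2^{O(k)}$ loopless noncrossing multigraphs with multiplicities at most 2.

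A subproblem consists of a window $W$, a terminal set $Z$, a noncrossing partition, a parity vector, and a demand set $X$ from Lemma~\ref{lem:demand}. We solve subproblems in order of increasing area.
\begin{description}
\item[(a)] If $Z=X=\emptyset$, the cost is zero.
\item[(b)] Otherwise, if $s\le\delta$, we require that $Z\ne\emptyset$ and that all terminals and demands meet $W$. We take the cheapest noncrossing multigraph on $Z$, with multiplicities at most 2, that has the required connections and parities.
\item[(c)] Otherwise we try all cuts $\lambda$, values $\eta$, portal sets $Y$, probe sets $\mathcal B$ encoded as in Lemma~\ref{lem:cut}, and subproblems for the two halves with $Z_i\subseteq Z\cup Y$. We impose the parity and connectivity conditions of Section~\ref{sec:alg}, with $G_0$ empty. At the root, where $Z=\emptyset$, we require instead that $Y$ be nonempty and connected. We also require that $\mathcal B\subseteq X_1\cup X_2$, and that each demand in $X\setminus(X_1\cup X_2)$ satisfy the first sentence of Lemma~\ref{lem:demand} with a probe in $\mathcal B$. The cost is that of the two halves, plus twice the length of $Y$, plus $c_2\eta|\mathcal B|$ for a constant $c_2$ fixed below.
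\end{description}
Since $2^{O(k)}=(n/\eps)^{O(1/\eps)}$, the running time is as claimed. The windows, terminals and demands constructed from $S$ give a feasible solution. By Lemma~\ref{lem:cut} and~\eqref{eq:sum}, its cost is at most
\[
L+\sum O\Bigl(\frac{s+\ell}k+k\eta\Bigr)=L+O(HL/k)=(1+O(\eps))L .
\]

It remains to turn any feasible solution into a tour. Draw the edges as shortest segments. Draw each stretch of a portal once or twice, as parity requires. This gives a connected Eulerian drawing. We process the windows from the bottom up, maintaining that the drawing comes within $2\delta$ of every demand of every processed window. For a window of type (b) this holds because one of its terminals meets it.

At a cut, consider a probe $B\in\mathcal B$. There are a point $x$ of the drawing and a point $x'\in B$ with $|x-x'|\le2\delta$. Take a grid of spacing $\eta$ that has $\lambda$ as one of its lines. Let $G$ consist of the edges of a block of $O(1)$ cells containing the disk of radius $c_1\eta$ about $x'$, together with a shortest segment joining $x'$ to these edges.

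A demand discharged through $B$ has a point in this block. It is connected, and it meets $\lambda$ or has diameter at least $2\eta$, so it cannot lie inside one open cell. Hence it meets $G$. Add two copies of the translate $G+(x-x')$ to the drawing. They pass through $x$, they come within $2\delta$ of all these demands, and their length is at most $c_2\eta$ for a suitable constant $c_2$.

After the root is processed, $n$ detours of length $O(\delta)$ reach the original regions. The tour has length at most the cost of the solution plus $O(\eps)$.
\end{proof}

\section{Conclusion}

Disjointness alone suffices for an approximation scheme in nearly polynomial time, and roundness alone suffices for a PTAS. Three questions remain.

\begin{description}
\item[(1)] Is there a PTAS for all disjoint connected regions? Our exponent has two factors of $\log\log n$. One arises in $k$, because each of the $\log H$ values of $g_t$ adds equally to the cost of the bought squares. The other arises in the length of a record in Lemma~\ref{lem:count}. We do not know how to remove them.
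\item[(2)] Is there a PTAS for overlapping axis-parallel squares of arbitrary sizes, or for pseudo-disks? Lemma~\ref{lem:probe} does not apply to regions with corners.
\item[(3)] Is there a constant-factor approximation for arbitrary overlapping connected regions, as asked in~\cite{M07}?
\end{description}

\end{document}
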